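\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\smd}{\operatorname{\underline{mod}}}
\newcommand{\sHom}{\operatorname{\underline{Hom}}}
\newcommand{\sEnd}{\operatorname{\underline{End}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\lra}{\longrightarrow}

\title[Realising simple-minded systems]{Realising simple-minded systems by
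stable equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a perfect field, a simple-minded system is shown to be the image of the
simple modules under a stable equivalence if and only if it contains every
non-projective simple module whose projective cover is not injective. The
equivalence can then be chosen of Morita type. This solves the strong
simple-image problem for all self-injective algebras over such a field, and it
reduces the Auslander-Reiten conjecture on stable equivalences to equivalences
of Morita type. Outside the self-injective case a question of Koenig and Liu is
answered in the negative: whenever $1\leq m\leq n$, there is an algebra with
$n$ non-projective simple modules and a simple-minded system of cardinality $m$.
\end{abstract}

\maketitle

\section{Introduction}

A Morita theory for a class of categories has two halves. One half says that
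equivalences preserve a certain kind of generating set. The other half says that
every such set comes from an equivalence, and that this equivalence can be given
by bimodules. For module categories and for derived categories both halves are
classical.

For the stable category $\smd A$ of an algebra $A$, Koenig and Liu \cite{KL}
proposed simple-minded systems as generating sets. Their main theorem
\cite[Theorem 3.2]{KL} is the first half: stable equivalences preserve
simple-minded systems. In particular, the images of the non-projective simple
modules under a stable equivalence form such a system. They asked whether each
system has as many members as $A$ has non-projective simple modules
\cite[Question 6.1]{KL}. This would imply the Auslander-Reiten conjecture, by
which we always mean the assertion that stably equivalent algebras have equally
many non-projective simple modules.

\emph{The purpose of this article is to supply the second half, by determining
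exactly which simple-minded systems come from stable equivalences and by
constructing bimodules for all of them.}

Several cases are known. Chan, Koenig and Liu \cite{CKL} called the question the
simple-image problem; its strong form asks for a stable equivalence of Morita
type. They solved the strong form for representation-finite self-injective
algebras over an algebraically closed field. Rickard and Rouquier \cite{RR}
recovered the associated graded algebra of a self-injective algebra from the
images of its simple modules, and asked for a theory producing the algebra
itself. Chen and Xing \cite{CX} showed that a quadratic monomial algebra has
only the obvious system, so that both questions have positive answers there.
The closest result is due to Fushimi \cite{Fu}. Using Koszul duality, he
identifies a Hom-finite algebraic triangulated category having a simple-minded
system with the stable category of Cohen-Macaulay modules over a dg algebra
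built from that system. Accordingly, no novelty is claimed here for the mere
existence of a triangle equivalence when $A$ is self-injective. What we add in
that case is the Morita type property. For other algebras $\smd A$ is in general
not triangulated, and the answer turns out to be different.

Our main result (Theorem \ref{main}) applies to every finite dimensional algebra
over a perfect field. A simple-minded system is the image of the simple modules
under a stable equivalence if and only if it contains each non-projective simple
module whose projective cover is not injective, and then it is such an image
under a stable equivalence of Morita type. For self-injective algebras the
condition is empty, so the strong simple-image problem has a positive answer
(Corollary \ref{selfinj}). Another consequence is that any stable equivalence is
the composite of one that preserves simple modules and one of Morita type. Hence
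the Auslander-Reiten conjecture reduces to equivalences of Morita type, and then
to finite fields (Corollaries \ref{AR} and \ref{finite}).

The condition cannot be dropped. For all $1\leq m\leq n$ we give a connected
monomial algebra with $n$ non-projective simple modules and a simple-minded
system with $m$ members (Theorem \ref{small}). Thus \cite[Question 6.1]{KL} has
a negative answer, already for an algebra of dimension $12$ with radical cube
zero. These systems do not come from stable equivalences, and we neither prove
nor disprove the Auslander-Reiten conjecture itself.

\section{Definitions and basic properties}

Unless stated otherwise, algebras are finite dimensional over a field $k$,
modules are finitely generated left modules, and sets of modules are taken up to
isomorphism. We write $P(Y)$ and $I(Y)$ for the projective cover and the
injective envelope of $Y$, and $\cS_A$ for the set of non-projective simple
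$A$-modules. A stable equivalence is any equivalence of stable categories. It is
\emph{of Morita type} if it is induced by $X\otimes_B-$, where ${}_AX_B$ and
${}_BX'_A$ are bimodules, projective on either side, with
$$X\otimes_BX'\simeq A\oplus P,\qquad X'\otimes_AX\simeq B\oplus Q$$
for projective bimodules $P$ and $Q$.

A \emph{node} is a simple module, neither projective nor injective, such that
the almost split sequence starting in it has projective middle term. Let $e(A)$
consist of the nodes and the indecomposable non-injective projective modules.
For a class $\mathcal C$ of modules, $\langle\mathcal C\rangle$ denotes its
closure under finite direct sums and direct summands. Put
$\langle\cS\rangle_1=\langle\cS\rangle$. For $t\geq2$, let $\langle\cS\rangle_t$
be the additive closure of the indecomposable modules $Y$ admitting an exact
sequence
$$0\lra Y'\lra Y\oplus P\lra Z\lra0$$
with $Y'\in\langle\langle\cS\rangle_{t-1}\cup e(A)\rangle$, $P$ projective and
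$Z\in\langle\cS\rangle$. These categories increase with $t$.

\begin{Def}[{\cite[Definition 2.1]{KL}}]\label{sms}
A set $\cS$ of indecomposable non-projective $A$-modules is a
\emph{simple-minded system} if it satisfies the following conditions.

{\rm(1) (orthogonality)} For $S,T\in\cS$, the space $\sHom_A(S,T)$ is zero if
$S\neq T$ and a division ring if $S=T$.

{\rm(2) (generation)} Each indecomposable non-projective module lies in
$\langle\cS\rangle_t$ for some $t$.
\end{Def}

In accordance with \cite[Proposition 2.7(2)]{KL}, a simple-minded system
contains all nodes; that is, a node does not count as generated merely because
it belongs to $e(A)$. Every simple-minded system is finite
\cite[Proposition 2.7(4)]{KL}. We begin with four elementary facts.

\begin{Lem}\label{basic}
Let $\cS$ be a simple-minded system over $A$.

$(1)$ A class of modules that contains $\cS$ and $A$, and is closed under
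extensions and direct summands, is all of $\md A$.

$(2)$ For each non-projective module $Y$ there is $S\in\cS$ with
$\sHom_A(Y,S)\neq0$.

$(3)$ Each non-isomorphism between members of $\cS$ factors through a projective
module.

$(4)$ A nonzero map from a module without projective summands to a simple module
does not factor through a projective module.
\end{Lem}

\begin{proof}
The class in (1) contains $e(A)$, and by induction it contains each
$\langle\cS\rangle_t$. For (2), note that $\sHom_A(Y,-)$ is half exact. If it
vanished on $\cS$, it would vanish everywhere by (1). Statement (3) follows from
orthogonality, since $\End_A(S)$ is local for $S\in\cS$. Finally, a map from a
module without projective summands to a projective module has its image in the
radical, which gives (4).
\end{proof}

The next proposition is the obstruction to realising a system. For algebras
without nodes it goes back to Martinez-Villa \cite{MV}. We give a proof that
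allows nodes.

\begin{Prop}\label{necessary}
Let $\alpha:\smd A\to\smd C$ be a stable equivalence of artin algebras, and let
$L$ be a non-projective simple $A$-module such that $P(L)$ is not injective.
Then $\alpha(L)$ is isomorphic in $\smd C$ to a simple module.
\end{Prop}

\begin{proof}
Put $Q=P(L)$, take the almost split sequence
$0\to Q\xrightarrow{f}E\xrightarrow{g}Z\to0$, and define a functor on $\smd A$ by
$$\Phi_Q=\Coker\bigl(\sHom_A(Z,-)\lra\sHom_A(E,-)\bigr).$$
Let $Y$ have no projective summands. Composition with $f$ maps $\Hom_A(E,Y)$
onto $\Hom_A(Q,Y)$, with kernel $\Hom_A(Z,Y)g$. It sends the maps that factor
through $P(Y)$ onto $\Hom_A(Q,\rad Y)$, because $Q\to P(Y)$ extends along $f$
exactly when its image lies in the radical. Thus, naturally in $Y$,
$$\Phi_Q(Y)\simeq\Hom_A(Q,\tp Y).$$
It follows that $\Phi_Q\neq0$, and that $\Phi_Q$ determines $L=\tp Q$. Indeed,
$L$ is the only indecomposable object $Y$ of $\smd A$ such that $\Phi_Q(Y)$ has
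a nonzero element killed by all non-isomorphisms from $Y$ to indecomposable
objects: a non-isomorphism starting in $L$ has its image in the radical, while
a nonzero element of $\Phi_Q(Y)$ always survives some map $Y\to L$.

An irreducible map between non-projective modules does not factor through a
projective module. So the second map of any almost split sequence stays minimal
right almost split in the stable category. Hence $\alpha(\underline g)$ is
isomorphic to $\underline{g'}$ for an almost split sequence
$0\to Q'\xrightarrow{f'}E'\xrightarrow{g'}Z'\to0$ of $C$-modules. As $Q$ is
projective, $\underline g$ is a monomorphism in $\smd A$. Therefore
$\underline{g'}$ is a monomorphism, and $\underline{f'}=0$. Since $f'$ is
irreducible, $Q'$ or $E'$ is projective. The second possibility is excluded by
$\Phi_Q\neq0$. So $Q'$ is projective and $\Phi_{Q'}\circ\alpha\simeq\Phi_Q$. In
particular $\Phi_{Q'}\neq0$, so $\tp Q'$ is not projective. The characterisation
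above now gives $\alpha(L)\simeq\tp Q'$.
\end{proof}

We are therefore led to the following condition on a simple-minded system $\cS$.
\begin{enumerate}
\item[$(*)$] \emph{$\cS$ contains every non-projective simple module whose
projective cover is not injective.}
\end{enumerate}
Assuming $(*)$, we put
$$\cN=\cS_A\setminus\cS,\qquad \omega=\langle P(L)\mid L\in\cN\rangle,\qquad
\cS^+=\cS\cup\{\text{simple projective modules}\}.$$
The modules in $\omega$ are projective-injective, and no member of $\cS^+$ lies
in $\omega$.

\begin{Lem}\label{omega}
Let $\cS$ be a simple-minded system satisfying $(*)$.

$(1)$ We have $\omega=\langle I(L)\mid L\in\cN\rangle$. If $S\in\cS$ is not
simple, then $P(S)$ and $I(S)$ lie in $\omega$.

$(2)$ Each non-isomorphism between members of $\cS^+$ factors through a module
in $\omega$.

$(3)$ Each module is a direct summand of a module having a filtration with
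subquotients in $\cS^+$.
\end{Lem}

\begin{proof}
(1) Let $\mathcal T$ and $\mathcal U$ be the sets of simple modules occurring in
the tops and in the socles, respectively, of the non-simple members of $\cS$.
A member of $\mathcal T$ is not projective, and it is not in $\cS$ by Lemma
\ref{basic}(3),(4). Together with Lemma \ref{basic}(2) this gives
$\mathcal T\subseteq\cN\subseteq\mathcal U$.

Let $L$ be a simple submodule of a non-simple $S\in\cS$, and let
$\pi:S\to S/L$ be the projection. The module $S/L$ is not projective, so there
is a map $g:S/L\to S'$ with $S'\in\cS$ and $\underline g\neq0$. The map $g\pi$
is nonzero and not invertible. By Lemma \ref{basic}(3),(4), the module $S'$ is
not simple and $g\pi$ lifts to a map $h:S\to P(S')$. We have $h(L)\neq0$, since
otherwise $g$ would lift to $P(S')$. Now $P(S')$ is injective, because
$\mathcal T\subseteq\cN$. So $I(L)$ is a summand of $P(S')$, that is,
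$I(L)\simeq P(L')$ for some $L'\in\mathcal T$. This defines an injection
$\mathcal U\to\mathcal T$. Consequently $\mathcal T=\cN=\mathcal U$, and (1)
follows.

(2) The sets $\mathcal T$ and $\mathcal U$ are disjoint from $\cS^+$. So if
$S\to S'$ is a nonzero non-isomorphism between members of $\cS^+$, then neither
$S$ nor $S'$ is simple. The map then factors through $P(S')\in\omega$.

(3) If a class of modules is closed under extensions, then so is the class of
direct summands of its members. It therefore suffices to treat the simple
modules $L\in\cN$. Let $\mathcal Z$ consist of the modules $Y$ with a projective
submodule $Q$ such that $Y/Q$ is filtered by $\cS$. This class is closed under
extensions: given $0\to Y_1\to Y\to Y_2\to0$ and such submodules
$Q_i\subseteq Y_i$, lift $Q_2$ to $Y$ and take $Q=Q_1\oplus Q_2$. By Lemma
\ref{basic}(1), $L$ is a summand of some $Y\in\mathcal Z$.

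Let $Q\subseteq Y$ be as above, let $\rho:Y\to L$ be a retraction, and let
$p:P(L)\to L$ be the projective cover. The restriction $\rho|_Q$ lifts to
$P(L)$. Since $P(L)$ is injective, the lift extends to a map $u:Y\to P(L)$. Then
$\rho-pu$ vanishes on $Q$, and it is the identity on $L$ by Lemma
\ref{basic}(4). Hence $L$ is a summand of $Y/Q$.
\end{proof}

\section{Realisation by stable equivalences}

In this section $k$ is perfect. Until Theorem \ref{main} we fix a simple-minded
system $\cS$ satisfying $(*)$.

We shall construct the module category of the new algebra directly, as a
category of iterated extensions of the members of $\cS^+$. The construction is a
concrete version of Laudal's non-commutative deformations of a family of modules
\cite{La}, with cochains confined to a complement of the coboundaries as in
Kuranishi theory \cite{GM}. Keeping only the semisimple part of the endomorphisms
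plays the role of passing to a positive model in \cite{Fu}.

Let $M$ be the direct sum of the members of $\cS^+$. By the Wedderburn-Malcev
theorem, the radical of $\End_A(M)^{op}$ is complemented by a separable
subalgebra $K$. Thus $M$ is an $A$-$K$-bimodule. For a $K$-module $V$ we write
$M_V=M\otimes_KV$. The functor $V\mapsto M_V$ is exact and faithful, and it
matches the simple $K$-modules with the members of $\cS^+$.

Let $\Hom_\omega(Y,Z)$ denote the space of homomorphisms modulo those that
factor through $\omega$, and let $\md A/\omega$ be the corresponding quotient
category. By Lemma \ref{omega}(2), the radical of $\End_A(M)$ consists precisely
of the maps that factor through $\omega$. Therefore
\begin{equation}\label{simples}
\Hom_K(U,V)\stackrel{\sim}{\lra}\Hom_\omega(M_U,M_V)
\qquad\text{for all }U,V\in\md K.
\end{equation}

Put $C^0(U,V)=\Hom_k(M_U,M_V)$, and let $C^1(U,V)$ be the space of $k$-linear
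maps $\xi:A\to C^0(U,V)$ with $\xi(1)=0$. The formula $(df)(a)=af-fa$ defines a
morphism $d:C^0\to C^1$ of $k$-bilinear bifunctors on $\md K$. Such bifunctors
are the same thing as modules over the semisimple algebra $K\otimes_kK^{op}$.
So we can fix a subbifunctor $\Gamma$ with
\begin{equation}\label{complement}
C^1=dC^0\oplus\Gamma.
\end{equation}

\begin{Def}
The objects of the category $\cH$ are the pairs $(V,\mu)$, with $V\in\md K$ and
$\mu\in\Gamma(V,V)$, that satisfy the following conditions.

{\rm(1)} The rule $a*x=ax+\mu(a)x$ makes $M_V$ into an $A$-module, denoted by
$F(V,\mu)$.

{\rm(2)} There is a chain of $K$-submodules
$0=V_0\subseteq\dots\subseteq V_r=V$ such that
$\mu(a)M_{V_i}\subseteq M_{V_{i-1}}$ for all $a\in A$ and all $i\geq1$.

A morphism $(U,\mu)\to(V,\nu)$ is a $K$-linear map $f$ such that
$Ff=1\otimes f:F(U,\mu)\to F(V,\nu)$ is $A$-linear.
\end{Def}

Suppose that $V'\subseteq V$ is a $K$-submodule for which $M_{V'}$ is a
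submodule of $F(V,\mu)$. The inclusion $V'\subseteq V$ splits and $\Gamma$ is a
bifunctor, so the cochains induced by $\mu$ on $V'$ and on $V/V'$ again lie in
$\Gamma$. They satisfy (2) for the induced chains. Thus $\cH$ is a $k$-linear
abelian category, with kernels and cokernels computed in $\md K$, and
$F:\cH\to\md A$ is exact and faithful. Objects have finite length and morphism
spaces are finite dimensional. By (2), the simple objects are the pairs $(V,0)$
with $V$ simple, and $F$ matches them with the members of $\cS^+$. We omit $\mu$
from the notation when it is not needed.

\begin{Lem}\label{ext}
For all $U,V\in\cH$, the map $\Hom_\cH(U,V)\to\Hom_\omega(FU,FV)$ is surjective
and the map $\Ext^1_\cH(U,V)\to\Ext^1_A(FU,FV)$ is bijective.
\end{Lem}

\begin{proof}
We first prove surjectivity on $\Ext^1$. For objects $(U,\mu)$ and $(V,\nu)$,
define $d':C^0(U,V)\to C^1(U,V)$ by
$$(d'f)(a)=(df)(a)+\nu(a)f-f\mu(a).$$
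Then $\Ext^1_A(FU,FV)$ is the space of derivations $A\to\Hom_k(FU,FV)$, a
subspace of $C^1(U,V)$, modulo $d'C^0(U,V)$. Choose decompositions
$U=\bigoplus U^i$ and $V=\bigoplus V^j$ of $K$-modules that split the chains in
(2), and give $C^0(U^i,V^j)$ and $C^1(U^i,V^j)$ the weight $j-i$. The map $d$
and the decomposition \eqref{complement} are homogeneous, while $d'-d$ strictly
lowers the weight. Induction on the weight gives
$$C^1(U,V)=d'C^0(U,V)+\Gamma(U,V).$$
So each extension class is represented by a derivation $\xi\in\Gamma(U,V)$. It
is then the image of the extension of $U$ by $V$ in $\cH$ with middle term
$$\Bigl(V\oplus U,\begin{pmatrix}\nu&\xi\\0&\mu\end{pmatrix}\Bigr).$$

Every extension in $\cH$ has this form, since it splits over $K$. If $U$ and $V$
are simple, then $d'=d$. In that case \eqref{complement} shows that the image of
the extension splits only if $\xi=0$. Together with \eqref{simples}, this proves
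the lemma for simple objects.

As the modules in $\omega$ are projective, an exact sequence
$0\to Z'\to Z\to Z''\to0$ of $A$-modules induces an exact sequence
\begin{multline*}
\Hom_\omega(Y,Z')\to\Hom_\omega(Y,Z)\to\Hom_\omega(Y,Z'')\\
\to\Ext^1_A(Y,Z')\to\Ext^1_A(Y,Z)\to\Ext^1_A(Y,Z'').
\end{multline*}
As they are also injective, there is a similar sequence in the first variable.
The functor $F$ maps the usual long exact sequences of $\cH$ to these. The two
four lemmas now yield surjectivity on $\Hom$ and injectivity on $\Ext^1$
simultaneously, by induction on the sum of the lengths of $U$ and $V$.
\end{proof}

\begin{Lem}\label{algebra}
$(1)$ Each $A$-module is a direct summand of some $FV$, and it is isomorphic in
$\md A/\omega$ to some $FV'$.

$(2)$ An object $V$ is projective, or injective, if and only if $FV$ is so.

$(3)$ Each object $V$ is a quotient of an object $T$ with
$FT\simeq P(FV)\oplus W$, and a subobject of an object $T'$ with
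$FT'\simeq I(FV)\oplus W'$, where $W,W'\in\omega$.
\end{Lem}

\begin{proof}
(1) By Lemma \ref{ext}, each module filtered by $\cS^+$ has the form $FV$. So by
Lemma \ref{omega}(3), any module $Y$ is the image of an idempotent endomorphism
of some $FV$. The class of this idempotent lifts to an idempotent along the
surjection of finite dimensional algebras $\End_\cH(V)\to\Hom_\omega(FV,FV)$.
Let $V'$ be the image of the lifted idempotent. Then $FV'\simeq Y$ in
$\md A/\omega$.

(2) This follows from (1) and the bijection on $\Ext^1$.

(3) Let $Z$ be the kernel of $P(FV)\to FV$. It lies in the radical, so it has no
nonzero summand in $\omega$. By (1) and the Krull-Schmidt theorem,
$Z\oplus W\simeq FU$ for some $U\in\cH$ and $W\in\omega$. By Lemma \ref{ext},
the sequence
$$0\lra Z\oplus W\lra P(FV)\oplus W\lra FV\lra0$$
is the image of an exact sequence $0\to U\to T\to V\to0$. The second assertion
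is proved dually.
\end{proof}

In particular $\cH$ has enough projective objects. Since it has finitely many
simple objects, we may identify $\cH$ with $\md B$ for a finite dimensional
$k$-algebra $B$. The exact functor $F$ is then isomorphic to $X\otimes_B-$,
where $X=FB$. The bimodule $X$ is projective over $B$ because $F$ is exact, and
over $A$ by Lemma \ref{algebra}(2).

The final step follows the pattern of the criteria of Rickard \cite{Ri} and of
Dugas and Martinez-Villa \cite{DM} for an exact functor to be of Morita type. We
give it in full, as $A$ need not be self-injective.

\begin{Lem}\label{morita}
The bimodules $X$ and $X'=\Hom_A(X,A)$ define a stable equivalence of Morita
type.
\end{Lem}

\begin{proof}
The bimodule $X'$ is projective over $A$, and
$G=X'\otimes_A-\simeq\Hom_A(X,-)$ is right adjoint to $F$. Write $\eta$ and
$\varepsilon$ for the unit and the counit. Let $\omega'$ consist of the
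$B$-modules $V$ with $FV\in\omega$. These are projective-injective by Lemma
\ref{algebra}(2).

\medskip
{\it Claim 1: $G$ maps $\omega$ into $\omega'$.}

Let $W\in\omega$. The module $GW$ is injective, since $F$ is exact. If $V$ is a
simple submodule of $GW$, then $\Hom_A(FV,W)\neq0$. The socle of $W$ lies in
$\langle\cN\rangle$ by Lemma \ref{omega}(1), so $FV\in\cS^+$ is not simple.
Hence $I(FV)\in\omega$. By Lemma \ref{algebra}(3), the injective envelope of $V$
lies in $\omega'$. This proves the claim.

\medskip
{\it Claim 2: Each $\eta_V$ is a split monomorphism with cokernel in $\omega'$,
and each $\varepsilon_Y$ is a split epimorphism with kernel in $\omega$.}

The map $F\eta_V$ is a split monomorphism. Since $F$ is exact, faithful and
injective on $\Ext^1$, so is $\eta_V$. The map $\varepsilon_{FV}$ is a split
epimorphism, and hence so is each $\varepsilon_Y$, by Lemma \ref{algebra}(1).

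By Claim 1, $F$ and $G$ induce an adjoint pair between $\md B/\omega'$ and
$\md A/\omega$. The functor induced by $F$ is full and dense by Lemmas \ref{ext}
and \ref{algebra}. It is also faithful: if $f:U\to V$ is such that $Ff$ factors
through $\omega$, then $\eta_Vf=GF(f)\eta_U$ factors through $\omega'$, and so
does $f$. Thus it is an equivalence. So $\eta$ and $\varepsilon$ become
invertible in the quotient categories, which proves the claim.

\medskip
By Claim 2 the module $FGA$ is projective, so $X'=GA$ is projective over $B$.
The unit and the counit give exact sequences of bimodules
$$0\to B\to X'\otimes_AX\to Q\to0,\qquad 0\to P\to X\otimes_BX'\to A\to0.$$
Their middle terms are projective as right modules. The first sequence stays
exact under $-\otimes_BV$ for every $V$, and the second one splits as a sequence
of right modules. So $Q$ and $P$ are projective as right modules. Moreover, all
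$Q\otimes_BV=\Coker\eta_V$ and all $P\otimes_AY=\Ker\varepsilon_Y$ are
projective-injective.

It follows, as in \cite{AR}, that $P$ and $Q$ are projective bimodules. To see
this for $P$, put $J=\rad A$ and take a minimal projective bimodule resolution
$P_\bullet\to P$. It splits as a complex of right modules, so
$P_\bullet\otimes_AA/J$ is a projective resolution of the projective module
$P\otimes_AA/J$. Since $k$ is perfect, the radical of $A^e=A\otimes_kA^{op}$ is
$J\otimes A+A\otimes J$, and so this resolution is minimal. Thus
$P_1\otimes_AA/J=0$, whence $P_1=0$. The same argument applies to $Q$.

Therefore the first sequence splits. For the second one, note that the
projective bimodule $P$ is a summand of $P\otimes_kA\simeq\Hom_k(DA,P)$, where
$DA=\Hom_k(A,k)$. Since $P$ is injective as a left module,
$$\Ext^1_{A^e}(A,\Hom_k(DA,P))\simeq\Ext^1_A(DA,P)=0.$$
So the second sequence splits as well.
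\end{proof}

\begin{Thm}\label{main}
Let $A$ be a finite dimensional algebra over a perfect field $k$, and let $\cS$
be a simple-minded system over $A$. The following statements are equivalent.

{\rm(a)} There are an artin algebra $C$ and a stable equivalence
$\smd C\to\smd A$ that maps $\cS_C$ onto $\cS$.

{\rm(b)} There are a finite dimensional $k$-algebra $B$ and a stable equivalence
of Morita type $\smd B\to\smd A$ that maps $\cS_B$ onto $\cS$.

{\rm(c)} $\cS$ contains every non-projective simple module whose projective
cover is not injective.
\end{Thm}

\begin{proof}
Clearly (b) implies (a). Proposition \ref{necessary}, applied to a quasi-inverse,
shows that (a) implies (c). Assume (c). By Lemma \ref{morita}, the functor
$F:\md B\to\md A$ induces a stable equivalence of Morita type. It matches the
simple $B$-modules with the members of $\cS^+$. By Lemma \ref{algebra}(2), the
non-projective ones correspond to the members of $\cS$.
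\end{proof}

\begin{Rem}
Perfectness has been used only to ensure that $A/\rad A$ and the division
algebras $\sEnd_A(S)$, $S\in\cS$, are separable over $k$. Under these assumptions
the theorem holds over any field. It does not extend verbatim to artin algebras.
Over $\mathbb Z/p^3$, the system $\{\mathbb Z/p^2\}$ is the image of the simple
module under the syzygy functor, but any additive functor to
$\md\mathbb Z/p^3$ sends a simple module to a module killed by $p$. We do not
know whether (c) implies (a) for all artin algebras.
\end{Rem}

\begin{Cor}\label{factor}
Let $A$ be an algebra over a perfect field and $C$ an artin algebra. Each stable
equivalence $\beta:\smd C\to\smd A$ is isomorphic to a composite of stable
equivalences
$$\smd C\lra\smd B\lra\smd A,$$
where the first one maps $\cS_C$ onto $\cS_B$ and the second one is of Morita
type.
\end{Cor}

\begin{proof}
By \cite[Theorem 3.2]{KL}, $\beta(\cS_C)$ is a simple-minded system. It satisfies
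(a), and hence (b). Compose $\beta$ with a quasi-inverse of the equivalence in
(b).
\end{proof}

\section{Self-injective algebras and the Auslander-Reiten conjecture}

Over a self-injective algebra, condition (c) is automatic. This gives the strong
form of the simple-image problem of \cite{CKL}, with no restriction on the
representation type.

\begin{Cor}\label{selfinj}
Let $A$ be a self-injective algebra over a perfect field. Each simple-minded
system over $A$ is the image of $\cS_B$ under a stable equivalence of Morita
type, for some self-injective algebra $B$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{main}. The algebra $B$ constructed there is self-injective by
Lemma \ref{algebra}(2).
\end{proof}

\begin{Rem}
Let $A$ be self-injective, indecomposable and non-simple over an algebraically
closed field. Using Linckelmann's theorem \cite[Theorem 2.1]{Li}, Chan, Koenig
and Liu \cite[Theorem A]{CKL} defined an injective map. Its source is the set of
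Morita equivalence classes of algebras without semisimple summands that are
stably equivalent of Morita type to $A$. Its target is the set of orbits of
simple-minded systems under stable self-equivalences of Morita type. They showed
that the map is bijective exactly when the conclusion of Corollary \ref{selfinj}
holds. So it is always bijective.
\end{Rem}

Koenig and Liu observed that a positive answer to their question on
cardinalities implies the Auslander-Reiten conjecture. For self-injective
algebras the two problems are in fact equivalent, as the next corollary shows.

\begin{Cor}\label{AR}
For an algebra $A$ over a perfect field the following statements are equivalent.

$(1)$ $|\cS_C|=|\cS_A|$ for each artin algebra $C$ stably equivalent to $A$.

$(2)$ $|\cS_B|=|\cS_A|$ for each algebra $B$ stably equivalent of Morita type to
$A$.

$(3)$ $|\cS|=|\cS_A|$ for each simple-minded system $\cS$ over $A$ satisfying
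$(*)$.
\end{Cor}

\begin{proof}
By Theorem \ref{main} and \cite[Theorem 3.2]{KL}, the left hand sides of the
three equations range over the same set of integers.
\end{proof}

Unlike an arbitrary stable equivalence, one of Morita type is described by
finitely many data. It can therefore be specialised.

\begin{Cor}\label{finite}
If the Auslander-Reiten conjecture holds for stable equivalences of Morita type
over finite fields, then it holds for all stable equivalences between finite
dimensional algebras over algebraically closed fields, in every characteristic.
\end{Cor}

\begin{proof}
By Corollary \ref{AR} it suffices to consider basic algebras $A$ and $B$ over an
algebraically closed field $k$ that are stably equivalent of Morita type. Choose
a basis of $A$ consisting of primitive orthogonal idempotents $e_i$ and bases of
the spaces $e_i(\rad A)e_j$, and do the same for $B$. The structure constants
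define forms of $A$ and $B$ over a finitely generated subring $R$ of $k$. After
adjoining finitely many elements to $R$, the following are also defined over
$R$: the bimodules $X,X',P,Q$, the split embeddings into free modules that
express their projectivity properties, and the two bimodule isomorphisms with
their inverses.

Reduce modulo a maximal ideal of $R$. The residue field is finite, and we obtain
a stable equivalence of Morita type over it. The chosen basis of $\rad A$ still
spans a nilpotent ideal, with quotient spanned by the $e_i$, and the dimensions
of the modules $Ae_i$ are unchanged. So the number of non-projective simple
modules is unchanged. The same holds for $B$.
\end{proof}

\section{Monomial algebras}

We now show that simple-minded systems violating $(*)$ exist, and that they can
have too few members. The field $k$ is arbitrary. Paths are written from right
to left, and $P_i$ and $L_i$ denote the projective and the simple module at the
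vertex $i$.

Definition \ref{sms} asks for a sequence for each indecomposable module
separately, so some care with direct summands is needed. Fix a set $\cS$ of
modules. Call a module \emph{reachable} if each of its indecomposable
non-projective summands lies in some $\langle\cS\rangle_t$. We shall use two
rules.

\medskip
(R1) \emph{Let $0\to Y'\to Y\oplus P\to S\to0$ be exact, with $Y$
indecomposable, $P$ projective and $S\in\cS$. If $Y'$ is reachable, then so is
$Y$.}

Indeed, we may assume that $Y$ is not projective. The projective-injective
summands of $Y'$ can then be cancelled against summands of $P$, and the other
indecomposable projective summands of $Y'$ belong to $e(A)$.

\medskip
(R2) \emph{Let $U\subseteq U'\subseteq P$, with $P$ projective and $P/U\in\cS$.
Let $Y\to U'/U$ be a surjection with $Y$ indecomposable. If the pullback
$Y\times_{U'/U}U'$ is reachable, then so is $Y$. In particular, $U'/U$ is
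reachable if it is indecomposable and $U'$ is reachable.}

This is (R1), as the pullback is isomorphic to the kernel of
$Y\oplus P\to P/U$.

\medskip
Call a simple module $L$ \emph{well placed} if $L\simeq U'/U$ as in (R2), with
$U'=N\oplus N'$, where $N\in\cS$ has simple top and $N'\subseteq U$ is
reachable. Well placed modules are reachable by (R2). For a surjection $Y\to L$,
the pullback in (R2) is $(Y\times_LN)\oplus N'$.

\begin{Lem}\label{reach}
Suppose that all simple modules are reachable, and that each indecomposable
module which is neither simple nor projective has a well placed simple quotient.
Then all modules are reachable.
\end{Lem}

\begin{proof}
We use induction on the dimension. Let $Y$ be indecomposable and neither simple
nor projective. Take a well placed quotient $L$, with $N$ as above, and put
$E=Y\times_LN$. The projection $E\to N$ is surjective, and
$\dim E-\dim N<\dim Y$. Since $N$ has simple top, we can write $E=E_0\oplus E_1$
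with $E_0$ indecomposable and $E_0\to N$ surjective. Both $E_1$ and the kernel of
$E_0\to N$ have dimension at most $\dim E-\dim N$, so they are reachable. By
(R1), $E_0$ is reachable. Hence so is $E$, and (R2) applies to $Y$.
\end{proof}

\begin{Thm}\label{small}
Let $1\leq m\leq n$. Over any field there is a connected monomial algebra $A$
with $n$ non-projective simple modules and a simple-minded system $\cS$ with $m$
members. For $m\geq2$ one can take $\rad^3A=0$. If $m<n$, then $\cS$ is not the
image of the simple modules under any stable equivalence.
\end{Thm}

\begin{proof}
In both cases below, the quiver is obtained from a quiver with $m$ vertices by
attaching $n-m$ branches
$$1\stackrel{z_s}{\lra}u_s\stackrel{w_s}{\lra}v_s\qquad(1\leq s\leq n-m)$$
at the vertex $1$. The simple projective modules are the $L_{v_s}$, so
$|\cS_A|=n$. Each vertex other than the $v_s$ will be the middle vertex of a
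nonzero path of length two, so there are no nodes. An indecomposable module
whose top involves only vertices $u_s$ and $v_s$ is simple or projective. By
Lemma \ref{reach} it therefore suffices to check that $\cS$ is orthogonal, that
$L_1,\dots,L_m$ are well placed, and that the $L_{u_s}$ are reachable. The last
assertion of the theorem will follow from Proposition \ref{necessary}: the
module $P_{u_s}\simeq Az_s$ lies in $\rad P_1$, so it is not injective, and
$L_{u_s}$ will not belong to $\cS$.

\medskip
{\it Case 1: $m\geq2$.} Start with the oriented cycle with arrows
$a_i:i\to i+1$, where indices are read modulo $m$. Attach the branches, and let
$A$ be the path algebra modulo all paths of length three. Put
$$U_i=\rad^2P_i,\qquad N_i=P_i/U_i,\qquad \cS=\{N_1,\dots,N_m\}.$$
The modules $N_i$ are not projective, and $Aa_i\simeq N_{i+1}$. The space
$\Hom_A(N_j,N_i)\simeq e_jN_i$ is spanned by the identity if $j=i$. If $j=i+1$,
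it is spanned by the composite $N_{i+1}\simeq Aa_i\subseteq P_i\to N_i$. In all
other cases it is zero. So $\cS$ is orthogonal.

We have $(U_i+Aa_i)/U_i\simeq L_{i+1}$, and
$$U_1+Aa_1=Aa_1\oplus\bigoplus_sAw_sz_s,\qquad U_i+Aa_i=Aa_i\quad(i\neq1).$$
The modules $Aw_sz_s$ are projective, so $L_1,\dots,L_m$ are well placed.
Finally $(U_1+Az_s)/U_1\simeq L_{u_s}$, and
$$U_1+Az_s=Aa_2a_1\oplus Az_s\oplus\bigoplus_{t\neq s}Aw_tz_t.$$
The first summand is one of $L_1,\dots,L_m$ and the others are projective. By
(R2), $L_{u_s}$ is reachable.

\medskip
{\it Case 2: $m=1$.} Start with the vertex $1$ and two loops $x$ and $y$. Attach
the branches and impose the relations
$$x^2,\quad y^2,\quad xyxy,\quad z_sy,\quad w_sz_sxy.$$
Then $\rad P_1=Ax\oplus Ay\oplus\bigoplus_sAz_s$, and the following modules have
the indicated bases, where $s$ runs through all branches:
\begin{align*}
Ay&:\ y,\ xy,\ yxy,\ z_sxy;\\
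Ayx&:\ yx,\ xyx,\ yxyx,\ z_sxyx;\\
Ax&:\ x,\ z_sx,\ w_sz_sx,\text{ and the basis of }Ayx.
\end{align*}
The modules $Az_s$, $Az_sx$ and $Aw_sz_sx$ are projective. Put
$$U=Ay\oplus Axyx\oplus\bigoplus_s(Az_s\oplus Aw_sz_sx),\qquad N=P_1/U,\qquad
\cS=\{N\}.$$
The non-projective module $N$ has basis $e_1,x,yx,z_sx$, and
$Ay\simeq N\simeq Ayx$. An endomorphism of $N$ sends $e_1$ to an element of
$e_1N$ killed by $y$, that is, to a linear combination of $e_1$ and $yx$. The
endomorphism $e_1\mapsto yx$ factors as $N\simeq Ayx\subseteq P_1\to N$. So
$\sEnd_A(N)=k$.

We have $(U+Ayx)/U\simeq L_1$, and $U+Ayx$ is the direct sum of $Ayx$, $Ay$ and a
projective submodule of $U$. Thus $L_1$ is well placed. It remains to reach the
modules $L_{u_s}$, which takes three steps.

First consider $E=Ax\times_{L_1}N$ and its element $g=(x,e_1)$. The element
$xg=(0,x)$ generates $0\oplus\rad N$, so $E=Ag$. Hence $E$ is a quotient of
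$P_1$, and it is indecomposable. The kernel of $E\to N$ is
$\rad(Ax)=Ayx\oplus\bigoplus_sAz_sx$, which is reachable. By (R1), $E$ is
reachable, and by (R2), so is $Ax$.

Next, $\rad N=(U+Ax)/U$ is indecomposable, being a quotient of $Ax$. The module
$U+Ax=Ax\oplus Ay\oplus\bigoplus_sAz_s$ is reachable. So $\rad N$ is reachable by
(R2).

Finally $(U+Az_sx)/U\simeq L_{u_s}$, and $U+Az_sx$ is the direct sum of
$Ay\simeq N$, of $Axyx\simeq\rad N$ and of a projective module. By (R2),
$L_{u_s}$ is reachable.
\end{proof}

\begin{Ex}
For $m=2$ and $n=3$, the algebra is given by the quiver
$$2\rightleftarrows1\lra u\lra v$$
with all paths of length three equal to zero. It has dimension $12$ and three
non-projective simple modules. The two modules $P_1/\rad^2P_1$ and
$P_2/\rad^2P_2$ form a simple-minded system.

For $m=n=1$, we obtain the local algebra $k\langle x,y\rangle/(x^2,y^2,xyxy)$ of
dimension $8$, with a system consisting of one uniserial module of length three.
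The algebra is not self-injective, so $(*)$ fails. Thus a system may have the
expected cardinality and still not come from a stable equivalence. In
characteristic two this example is a degeneration of the group algebra of the
dihedral group of order eight, together with a three-dimensional endotrivial
module.
\end{Ex}

Koenig and Liu call an orthogonal set \emph{weakly simple-minded} if it satisfies
the conclusion of Lemma \ref{basic}(2). They ask whether such a set is always
simple-minded \cite[Section 5]{KL}. This holds for quadratic monomial algebras
\cite{CX}; for the self-injective case see \cite{Zh}. The idea of Case 1 gives a
counterexample with a single member.

\begin{Ex}
Let $A=k\langle x,y\rangle/(x,y)^3$, $J=\rad A$ and $N=A/J^2$. Each element of
$J\setminus J^2$ generates a copy of $N$, so $\sEnd_A(N)=k$ as in Case 1. There is
an exact sequence
$$0\lra J\lra J/J^2\oplus A\lra N\lra0,\qquad J\simeq N^2.$$
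Hence $\sHom_A(Y,N)=0$ forces $\sHom_A(Y,k)=0$, and then $Y$ is projective. So
$\{N\}$ is weakly simple-minded.

Now consider any exact sequence $0\to Y'\to k\oplus P\to N^r\to0$ with $P$
projective. If $k\to N^r$ is zero, then $k$ is a summand of $Y'$. Otherwise
$r\geq1$, and $Y'$ is isomorphic to the preimage in $P$ of a line in $JN^r$. Up to
a projective summand, this preimage is $N\oplus k^{4r-2}$. In both cases $k$ is
a summand of $Y'$. Moreover $k$ is not a node, since $x^2\neq0$. By induction,
$k$ lies in no $\langle N\rangle_t$. So $\{N\}$ is not simple-minded.
\end{Ex}

Our examples have too few members, never too many. What remains of
\cite[Question 6.1]{KL} is an inequality.

\begin{Ques}
Is $|\cS|\leq|\cS_A|$ for every algebra $A$ and every simple-minded system $\cS$
over $A$?
\end{Ques}

A positive answer, applied to a stable equivalence and to its quasi-inverse,
would give the Auslander-Reiten conjecture. By Corollary \ref{AR}, a negative
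answer for a self-injective algebra over a perfect field would disprove it.

\end{document}
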